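\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathrm{F}}

\title{Sparse principal component analysis via convex penalisation: an unconditional statistical and computational trade-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors and without any complexity-theoretic hypothesis, how many observations a convex method needs to estimate a $k$-sparse principal component. We allow any estimator that maximises explained variance minus a convex penalty over positive semidefinite matrices of trace at most one, and measure its cost by the size $R$ of a semidefinite representation of the penalty. In the Gaussian spiked model with signal strength $\theta$ and dimension $p\le n/2$, every solution is asymptotically orthogonal to the true component once $n\theta^2$ falls below $\min(p,k^2/\log R)$ by logarithmic factors. This holds even if an oracle selects the penalty from a list of $R$ candidates. Ordinary principal component analysis and a relaxation built from axis-aligned projections together attain the boundary. In higher dimensions we obtain a minimax version of this trade-off for weak signals, and the quadratic threshold for all solutions of bounded $\ell_1$-norm. Our bounds concern the estimate itself, whereas existing bounds for semidefinite hierarchies concern their optimal values.
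\end{abstract}

\section{Introduction}

Sparse principal component analysis (SPCA) is a standard example of a problem in which statistical accuracy and computational speed appear to conflict. Suppose that $X_1,\ldots,X_n$ are independent with distribution $N_p(0,I_p+\theta vv^\top)$, where $\theta\in(0,1]$ and $v$ belongs to the set $\mathcal B_0^{p-1}(k)$ of unit vectors with at most $k$ non-zero entries. Write $\hat\Sigma:=n^{-1}\sum_{i=1}^nX_iX_i^\top$. Maximising $u^\top\hat\Sigma u$ over $\mathcal B_0^{p-1}(k)$ gives a consistent estimator $\hat v$ when $n\theta^2\gg k\log p$, and this is essentially the best possible \citep{Vu2013,Cai2013}. For $k\ll\sqrt p$, on the other hand, the known polynomial time procedures need $n\theta^2$ to be of order at least $k^2$ \citep[e.g.][]{Johnstone2009,Vu2013a,Wang2016,Kumar2026}.

More computation can compensate for less data between these two thresholds. \citet{Gataric2020} express this through the number of axis-aligned random projections used by their algorithm: polynomially many suffice in large samples, while exponentially many reach the statistical limit. \citet{Ding2024} and \citet{Holtzman2020} give algorithms whose running time is roughly $\exp\{k^2/(n\theta^2)\}$. The evidence that such costs are necessary comes mainly from reductions that assume the Planted Clique Hypothesis \citep{Berthet2013,Wang2016,Brennan2019} and from calculations with low-degree polynomials \citep{Ding2024}.

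It is natural to seek unconditional results for convex methods, which provide a large share of the estimators with global guarantees. \citet{Chandrasekaran2013} proposed to study the exchange of time for data through hierarchies of convex relaxations. For SPCA, \citet{Krauthgamer2015} showed that, in the regime they consider, the relaxation of \citet{dAspremont2007} has no accurate rank-one solution below the quadratic threshold. \citet{Ma2015} treated the sum-of-squares relaxation of degree four, and \citet{Potechin2020} proved integrality gaps for degrees up to a small power of $p$.

These results leave two questions open. The first is whether some other relaxation or penalty could do better. The second is whether the \emph{solution} of a strong relaxation is actually a poor estimator, since an integrality gap only concerns its \emph{value}. To see the difference, suppose that we maximise $\tr(\hat\Sigma M)$ over
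\[
(1-\epsilon)\,\mathrm{conv}\{uu^\top:u\in\mathcal B_0^{p-1}(k)\}+\epsilon\,\{M\succeq0:\tr M=1\}.
\]
The solution is $(1-\epsilon)\hat v\hat v^\top+\epsilon\hat u\hat u^\top$, where $\hat u$ is the leading eigenvector of $\hat\Sigma$. Under pure noise, the value exceeds one by an amount of order at least $\epsilon\sqrt{p/n}$, which may be far larger than $\theta$. The solution is neither sparse nor of rank one. Nevertheless, it is consistent whenever $\hat v$ is consistent and $\epsilon\to0$.

In this paper we address both questions. Section~\ref{s:method} introduces the class of convex penalised estimators and the size $R$ of a penalty. In Section~\ref{s:theory}, we show that for $p\le n/2$ all such estimators are asymptotically orthogonal to $v$ when
\[
n\theta^2\log^4(np)\ll\min\Bigl\{p,\frac{k^2}{\log(nR)}\Bigr\},
\]
and that this boundary is attained up to logarithmic factors. We also give two results for arbitrary $p$. The penalty need not be separable or symmetric, need not arise from a relaxation, and may be tuned with knowledge of $v$. The proofs are in Section~\ref{s:proofs}.

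Lower bounds on the risk of broad classes of penalised estimators are known in regression \citep{Zhang2017,Celentano2022}. Here convexity alone is no obstacle, because $\hat v$ solves a convex problem of exponential size, so the proof must make use of $R$. For this we draw on the theory of semidefinite lifts \citep{Gouveia2013,Lee2015}. Exponential lower bounds on the sizes of such lifts were obtained recently by \citet{OpenAI2026}, \citet{Kothari2026} and \citet{Preprint2026}. The last of these shows, in its Theorem~3.4, that a positive semidefinite matrix-valued function on the cube is, after smoothing, close to a positive semidefinite polynomial of low degree. Our Lemma~\ref{Lem:Approx} is a version of this principle, for which we include a proof. Random objectives were used to bound the sizes of linear programmes by \citet{BrownCohen2019} and \citet{Fawzi2018}. The ingredient that takes us from values to solutions is a stability argument, in which a hypothetical signal is compared with a small number of additional noise observations.

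\paragraph{Notation.} We write $[r]:=\{1,\ldots,r\}$, and $\mathbb S^p$ and $\mathbb S^p_+$ for the symmetric and positive semidefinite $p\times p$ matrices, with $\langle A,M\rangle:=\tr(AM)$. The operator, Frobenius and entrywise $\ell_1$-norms are $\|\cdot\|_\op$, $\|\cdot\|_\F$ and $\|\cdot\|_1$. For $J\subseteq[p]$, the principal submatrix of $M$ indexed by $J$ is $M^{(J,J)}$, and $P_J$ is the diagonal projection onto the coordinates in $J$. For $K\subseteq\mathbb S^p$, let $h_K(A):=\sup_{M\in K}\langle A,M\rangle$. A \emph{flat $k$-sparse vector} has $k$ entries equal to $\pm k^{-1/2}$ and the rest zero. For a random scalar or matrix $Y$, let $\|Y\|_{L^r}:=(\E\|Y\|_\F^r)^{1/r}$. The letters $c,C$ denote positive universal constants that may change between occurrences, and $a\lesssim b$ means $a\le Cb$.

\section{SPCA via convex penalisation}\label{s:method}

\subsection{Penalties and their sizes}

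Let $\mathcal F_p:=\{M\in\mathbb S_+^p:\tr M\le1\}$. A \emph{penalty of size at most $R$} on $\mathcal F_p$ is a function of the form
\begin{equation}\label{Eq:Lift}
\Omega(M)=\inf\{\psi(U):U\in\mathcal U,\ \pi(U)=M\},
\end{equation}
where $\mathcal U$ is a non-empty intersection of $\mathbb S_+^R$ with an affine subspace, $\pi$ is an affine map with $\pi(\mathcal U)\subseteq\mathcal F_p$, and $\psi$ is an affine function that is bounded below on $\mathcal U$. We call $\pi(\mathcal U)$ the domain of $\Omega$, and $\Omega=\infty$ elsewhere. We place no restriction on the number of linear equations or on the magnitudes of the coefficients. The associated estimator is a solution $\hat M$ of the problem defining
\[
H_\Omega(\hat\Sigma):=\sup_{M\in\mathcal F_p}\bigl\{\langle\hat\Sigma,M\rangle-\Omega(M)\bigr\}.
\]

Linear inequalities, second-order cone constraints and multiple semidefinite constraints can all be placed in a block diagonal $U$. Thus the relaxation of \citet{dAspremont2007} and the $\ell_1$-penalised versions studied for a single component by \citet{Vu2013a} and \citet{Wang2016} have size polynomial in $p$. So do their variants with group or squared Frobenius penalties. A sum-of-squares relaxation of degree $t$ has size $p^{O(t)}$.

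In practice, tuning parameters are chosen from the data and optimisation is inexact. To cover both, we fix penalties $\Omega_1,\ldots,\Omega_A$, with $A\le R$ and each of size at most $R$. We write $H_a:=H_{\Omega_a}$ and define
\[
\hat{\mathcal M}:=\bigcup_{a\in[A]}\bigl\{M\in\mathcal F_p:\langle\hat\Sigma,M\rangle-\Omega_a(M)\ge H_a(\hat\Sigma)-\theta\bigr\}.
\]
Our lower bounds apply to the element of $\hat{\mathcal M}$ that is best aligned with $v$. We measure alignment by $v^\top Mv\in[0,1]$, which equals $\cos^2\measuredangle(u,v)$ when $M=uu^\top$ for a unit vector $u$. In general, $\|M-vv^\top\|_\F\ge1-v^\top Mv$.

\subsection{A relaxation based on axis-aligned projections}

For $d\in\{2,\ldots,k\}$, let $\mathcal C_d$ be the set of matrices of trace one of the form $\sum_{|J|=d}M_J$, where $M_J=P_JM_JP_J\succeq0$. Define
\[
K_d:=\Bigl\{M\in\mathbb S^p_+:\frac{d-1}{k-1}M+\frac{k-d}{k-1}\diag(M)\in\mathcal C_d\Bigr\},
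\]
where $\diag(M)$ is the diagonal part of $M$. All elements of $K_d$ have trace one. The penalty that is zero on $K_d$ and infinite elsewhere has size at most $p+d\binom pd\le2p^d$. It is a convex counterpart of the aggregation of $d$-dimensional projections in \citet{Gataric2020}. Similar passages from $k$-sparse to $d$-sparse vectors are used by \citet{dOrsi2020} and \citet{Ding2021}.

\section{Theoretical guarantees}\label{s:theory}

Throughout, we assume that $p\ge3$, $2\le k\le p\le R$, $\theta\in(0,1]$ and $n\theta^2\ge k\log p$. The last condition places us at or above the order of the statistical threshold. We set
\[
\ell:=\log(np),\qquad q_*:=\min\Bigl\{p,\frac{k^2}{\log(nR)}\Bigr\}.
\]
In the next two theorems, $v$ is uniformly distributed on the flat $k$-sparse vectors and, given $v$, the observations are independent $N_p(0,I_p+\theta vv^\top)$ random vectors. Our main result is as follows.

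\begin{theorem}\label{Thm:Main}
If $p\le n/2$, then for any list of at most $R$ penalties of size at most $R$,
\[
\E\sup_{M\in\hat{\mathcal M}}v^\top Mv\lesssim\ell\,\Bigl(\frac{n\theta^2}{q_*}\Bigr)^{1/4}.
\]
\end{theorem}

For example, suppose that $n$ and $p$ are polynomial in $k$, that $k^2\le p\le n/2$, and that $n\theta^2=k^{2-\epsilon}$ for a fixed $\epsilon\in(0,1)$. Then $\hat v$ is consistent, but a convex method whose expected alignment is bounded away from zero needs $\log R\ge k^{\epsilon-o(1)}$. In particular, a sum-of-squares estimator needs degree $k^{\epsilon-o(1)}$. If the list is invariant under signed permutations of the coordinates, then the bound holds for each fixed flat $v$.

The next result allows $p\gg n$ and constant $\theta$. Recall that $\|vv^\top\|_1\le k$, and that the relaxation of \citet{dAspremont2007} imposes this bound as a constraint.

\begin{theorem}\label{Thm:HighDim}
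If $k^2\le p$ and $b\in[k,n/\log p]$, then for any list of at most $R$ penalties of size at most $R$,
\[
\E\sup_{M\in\hat{\mathcal M}:\|M\|_1\le b}v^\top Mv\lesssim\ell^{5/4}\Bigl(\frac{b\,\theta\sqrt n\,\log(nR)}{k^2}\Bigr)^{1/2},
\]
where an empty supremum is zero.
\end{theorem}

Taking $b=k$, we see that every strengthening of that relaxation by further constraints or penalties, with total size $R$, gives an asymptotically orthogonal estimator when $n\theta^2\ll k^2/\{\ell^5\log^2(nR)\}$.

The $\ell_1$ condition is not needed for a minimax statement over general covariance matrices. Let $\mathcal G$ be the set of $\Sigma\in\mathbb S^p_+$ whose two largest eigenvalues satisfy $\lambda_2+\theta\le\lambda_1\le2$ and whose leading eigenvector $v_1$ belongs to $\mathcal B_0^{p-1}(k)$.

\begin{cor}\label{Cor:Minimax}
For any $p$ and any list of at most $R$ penalties of size at most $R$, there exists $\Sigma\in\mathcal G$ such that, for independent $N_p(0,\Sigma)$ observations,
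\[
\E\sup_{M\in\hat{\mathcal M}}v_1^\top Mv_1\lesssim\ell\,\Bigl(\frac{n\theta^2}{q_*}\Bigr)^{1/4}+\ell\sqrt\theta.
\]
\end{cor}

The following proposition shows that the dependence on $R$ in Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Minimax} gives the correct threshold.

\begin{proposition}\label{Prop:Upper}
Let $\hat M_d$ maximise $\langle\hat\Sigma,M\rangle$ over $K_d$. For independent $N_p(0,\Sigma)$ observations with $\Sigma\in\mathcal G$,
\[
\E\bigl(1-v_1^\top\hat M_dv_1\bigr)\lesssim\Bigl(\frac{k^2\log p}{d\,n\theta^2}\Bigr)^{1/2}.
\]
\end{proposition}

Hence, for $2p^2\le R\le2p^k$, a penalty of size at most $R$ gives consistency when $n\theta^2\gg k^2\log^2p/\log R$. Ordinary PCA is consistent when $n\theta^2\gg p$. Up to logarithmic factors, the critical effective sample size for convex methods is therefore $\min(p,k^2/\log R)$. This holds in the spiked model for $p\le n/2$, and over $\mathcal G$ for every $p$ provided that $\ell^2\theta\to0$.

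We note the limits of these results. They concern convex methods, and not all polynomial time algorithms. In the spiked model with $p>n/2$, Theorem~\ref{Thm:HighDim} needs the $\ell_1$ condition, and its lower bound on $\log R$ is roughly $k/(\theta\sqrt n)$, the square root of the upper bound. Moreover, the results concern the solution matrix and not arbitrary functions of it. They do control its leading eigenvector $\tilde v$ whenever the leading eigenvalue is not too small, since $(\tilde v^\top v)^2\le v^\top\hat Mv/\lambda_1(\hat M)$. Some restriction of this kind is unavoidable. Indeed, for $\Omega(M)=\frac t2\|M-I_p/(2p)\|_\F^2$ and large $t$, the solution is $I_p/(2p)+\hat\Sigma/t$, from which $\hat\Sigma$ can be recovered.

Both theorems follow from a statement about pure noise. It says that a random sparse perturbation of size $\tau$, which may be much larger than $\theta$, increases the optimal value by only $O(\theta)$. Let $\theta_*:=\ell^{-1}\sqrt{q_*/n}$.

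\begin{proposition}\label{Prop:Stability}
Let $q$ and $n_0$ be integers with $\max(k,q_*)\le q\le p$ and $n/2\le n_0\le n$. Let $W:=n^{-1}\sum_{i=1}^{n_0}\xi_i\xi_i^\top$, where the $\xi_i$ are independent $N_q(0,I_q)$ vectors, and let $v$ be an independent, uniformly distributed flat $k$-sparse vector in $\mathbb R^q$. Let $\Omega_1,\ldots,\Omega_A$, with $A\le R$, be penalties of size at most $4R^2$ whose domains lie in a compact convex set $K\subseteq\mathcal F_q$ containing $0$. Suppose that
\[
w\ge\max\bigl\{\theta_*,\ \E h_K(W-\E W)\bigr\}\qquad\text{and}\qquad\delta:=\frac{\theta w}{\theta_*^2}\le\frac14.
\]
There is a universal constant $c_0>0$ such that, with $\tau:=c_0\theta/\sqrt\delta$,
\[
\E\max_{a\in[A]}\bigl\{H_a(W+\tau vv^\top)-H_a(W)\bigr\}\lesssim\theta.
\]
\end{proposition}

The proof considers the effect of $m\ll n$ further centred noise observations. By exchangeability, they raise the expected optimal value by $O(wm/n)$. On the other hand, for a penalty of small size they raise it at least as much as a sparse perturbation of size $c\,\theta_*\sqrt{m/n}$, up to fluctuations. The first quantity is linear in $m/n$ and the second is of the order of its square root, and we choose $m$ to make the first of order $\theta$.

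\section{Proofs of theoretical results}\label{s:proofs}

We use the following standard bounds \citep[e.g.][Chapters~2 and~4]{Vershynin2018}. Let $E$ be the error of the sample covariance matrix of $n\ge\log p$ independent centred Gaussian vectors in $\mathbb R^p$ whose covariance has operator norm at most $2$. Then $\E\|E\|_\op\lesssim\sqrt{p/n}+p/n$. Moreover, $\E\max_{i,j}|E_{ij}|$ and $\E\|Eu\|_\infty$, for a fixed unit vector $u$, are both at most $C\sqrt{\log p/n}$. Finally, if $d\log p\le n$, then $\E\max_{|J|=d}\|E^{(J,J)}\|_\op\lesssim\sqrt{d\log p/n}$.

\begin{proof}[Proof of Theorems~\ref{Thm:Main} and~\ref{Thm:HighDim}]
For Theorem~\ref{Thm:Main}, let $K:=\mathcal F_p$. For Theorem~\ref{Thm:HighDim}, let $K:=\{M\in\mathcal F_p:\|M\|_1\le b\}$ and add the constraint $M\in K$ to each penalty, discarding any whose domain becomes empty. The new penalties have size at most $R+2p^2+1\le4R^2$. Each element of $\hat{\mathcal M}\cap K$ is within $\theta$ of optimal for one of them, so it suffices to treat the new list.

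\emph{Reduction to pure noise.} Let $Z\in\mathbb R^{n\times p}$ have independent standard normal entries, independent of $v$, and let $\hat\Sigma_0:=Z^\top Z/n$ and $E:=\hat\Sigma_0-I_p$. With $\alpha:=\sqrt{1+\theta}-1\le\theta/2$, we may take the data matrix to be $Z(I_p+\alpha vv^\top)$. Then
\[
\hat\Sigma=\hat\Sigma_0+\theta vv^\top+\alpha(vv^\top E+Evv^\top)+\alpha^2(v^\top Ev)vv^\top.
\]
Setting $\zeta:=\sup_{M\in K}|v^\top MEv|+|v^\top Ev|$, we deduce that
\[
-\theta\zeta\le\langle\hat\Sigma-\hat\Sigma_0,M\rangle\le\theta(1+\zeta)\qquad\text{for all }M\in K.
\]
Thus, if $M$ is within $\theta$ of optimal for $\Omega_a$ at $\hat\Sigma$, then
\[
\langle\hat\Sigma_0,M\rangle-\Omega_a(M)\ge H_a(\hat\Sigma)-\theta(2+\zeta)\ge H_a(\hat\Sigma_0)-2\theta(1+\zeta).
\]
Using $M$ as a candidate in the problem defining $H_a(\hat\Sigma_0+\tau vv^\top)$, we obtain for every $\tau>0$ that
\begin{equation}\label{Eq:Reduction}
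\tau\sup_{M\in\hat{\mathcal M}}v^\top Mv\le\max_{a\in[A]}\bigl\{H_a(\hat\Sigma_0+\tau vv^\top)-H_a(\hat\Sigma_0)\bigr\}+2\theta(1+\zeta).
\end{equation}

In both settings $\E\zeta\lesssim1$. For Theorem~\ref{Thm:Main}, we have $\zeta\le2\|Ev\|_2$ and $\E\|Ev\|_2^2=(p+1)/n\le1$. For Theorem~\ref{Thm:HighDim}, we have $\E(v^\top Ev)^2=2/n$ and
\[
|v^\top My|\le(y^\top My)^{1/2}\le\sqrt b\,\|y\|_\infty\qquad\text{for }M\in K,\ y\in\mathbb R^p,
\]
and we take $y=Ev$ and use $b\log p\le n$. Consequently, whenever Proposition~\ref{Prop:Stability} bounds the expectation of the maximum in~\eqref{Eq:Reduction}, we obtain
\begin{equation}\label{Eq:Conclusion}
\E\sup_{M\in\hat{\mathcal M}}v^\top Mv\lesssim\sqrt\delta.
\end{equation}
This bound is trivial for $\delta>1/4$, so we may assume that $\delta\le1/4$ in what follows.

\emph{Theorem~\ref{Thm:HighDim}.} Apply Proposition~\ref{Prop:Stability} with $q=p$ and $n_0=n$. Since $h_K(E)\le b\max_{i,j}|E_{ij}|$ and $b\ge k$, we may take $w=Cb\sqrt{\log p/n}$. Here $q_*=k^2/\log(nR)$, so
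\[
\delta=C\ell^2\,\frac{b\,\theta\sqrt{n\log p}\,\log(nR)}{k^2},
\]
and~\eqref{Eq:Conclusion} gives the result.

\emph{Theorem~\ref{Thm:Main}.} We localise to a random block of coordinates. If $q_*<k$, then $n\theta^2>q_*$ and there is nothing to prove. Otherwise, let $q:=\lceil q_*\rceil$. Generate $v$ by first choosing a uniformly random set $J\subseteq[p]$ of cardinality $q$, and then a uniformly random flat $k$-sparse vector supported in $J$. Let $\Pi$ be the orthogonal projection in $\mathbb R^n$ onto the span of the columns of $Z$ outside $J$, which almost surely has rank $p-q$. Then
\[
\hat\Sigma_0=A_0+n^{-1}Z^\top(I_n-\Pi)Z,\qquad\text{where }A_0:=n^{-1}Z^\top\Pi Z.
\]
The second summand vanishes outside $J\times J$. Conditional on $J$, $\Pi$ and $\Pi Z$, its $(J,J)$ block is independent of $v$ and has the distribution of $W$ in Proposition~\ref{Prop:Stability}, with $n_0=n-p+q\ge n/2$.

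Under this conditioning, define penalties on $\mathcal F_q$ by
\[
\tilde\Omega_a(M'):=\inf\bigl\{\Omega_a(M)-\langle A_0,M\rangle:M^{(J,J)}=M'\bigr\}.
\]
These have size at most $R$, since only $\pi$ and $\psi$ change in~\eqref{Eq:Lift}. Moreover, $H_{\tilde\Omega_a}(Y^{(J,J)})=H_a(A_0+Y)$ whenever $Y$ vanishes outside $J\times J$. We may therefore apply Proposition~\ref{Prop:Stability} conditionally, with $\mathcal F_q$ in place of $K$ and $w=C\sqrt{q_*/n}$. This gives~\eqref{Eq:Conclusion} with $\delta=C\ell^2(n\theta^2/q_*)^{1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Minimax}]
Let $p':=\min(p,\lfloor n/2\rfloor)$ and $J:=[p']$. If $p'<\max(k,3)$, then $\theta^2\ge k/n\ge1/5$ and the bound is trivial. Otherwise, consider $\Sigma=P_J+\theta vv^\top\in\mathcal G$, where $v$ is a uniformly random flat $k$-sparse vector supported in $J$. Then $\hat\Sigma$ vanishes outside $J\times J$. If $M$ is within $\theta$ of optimal for $\Omega_a$, then $M^{(J,J)}$ is within $\theta$ of optimal for the penalty $M'\mapsto\inf\{\Omega_a(M):M^{(J,J)}=M'\}$, which has size at most $R$. We apply Theorem~\ref{Thm:Main} in dimension $p'$, noting that $\min\{p',k^2/\log(nR)\}\ge\min(q_*,n)/3$. This proves the bound on average over $v$, and hence for some $v$.
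\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Upper}]
Let $S$ be a set of cardinality $k$ containing the support of $v_1$, and let $J$ be a uniformly random subset of $S$ of cardinality $d$. Then
\[
\frac{d-1}{k-1}v_1v_1^\top+\frac{k-d}{k-1}\diag(v_1v_1^\top)=\frac kd\,\E\bigl(P_Jv_1v_1^\top P_J\bigr)\in\mathcal C_d,
\]
so $v_1v_1^\top\in K_d$. Write $E:=\hat\Sigma-\Sigma$ and $e_d:=\max_{|J|=d}\|E^{(J,J)}\|_\op$. For $M\in K_d$, the definition of $K_d$ and the bound $|\langle E,\diag(M)\rangle|\le e_d$ give
\[
|\langle E,M\rangle|\le2\,\frac{k-1}{d-1}\,e_d\le\frac{4k}{d}\,e_d.
\]
By the eigengap condition and the optimality of $\hat M_d$,
\[
\theta\bigl(1-v_1^\top\hat M_dv_1\bigr)\le\langle\Sigma,v_1v_1^\top-\hat M_d\rangle\le\langle E,\hat M_d-v_1v_1^\top\rangle\le\frac{8k}{d}\,e_d.
\]
The result follows on taking expectations.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Stability}]
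Let $r:=\log(nR)\ge2$. We have $\theta_*^2\le k^2/(nr)$ and $k\le n\theta^2$. Since $\delta\le1$ and $w\ge\theta_*$, we also have $\theta\le\theta_*$ and $w\le\theta_*^2/\theta$. It follows that
\begin{equation}\label{Eq:Parameters}
r\le n\theta^2,\qquad rw\le n\theta^3,\qquad\frac\theta w\le\delta,\qquad\delta\ge\frac{\theta}{\theta_*}\ge k^{-1/2}.
\end{equation}
Set $m:=\lceil n\theta/w\rceil$. By~\eqref{Eq:Parameters}, $n\theta/w\ge1$, so $m\le2n\theta/w\le n/2\le n_0$. Extend the sample to $\xi_1,\ldots,\xi_{n_0+m}$, and let $S_j:=\sum_{i=1}^j(\xi_i\xi_i^\top-I_q)$ and $S':=S_{n_0+m}-S_{n_0}$. Define the random convex function
\[
F(Y):=\max_{a\in[A]}\bigl\{H_a(W+Y)-H_a(W)\bigr\},\qquad Y\in\mathbb S^q.
\]
All subgradients of $F$ and of the $H_a$ lie in $K$. In particular, $H_a(Y+Y')\le H_a(Y)+h_K(Y')$, and these functions are $1$-Lipschitz in operator norm.

\emph{Step 1: additional observations have little effect.} Conditional on the unordered sample of size $n_0+m$, the expectation of $(1+m/n_0)S_{n_0}$ is $S_{n_0+m}$. By Jensen's inequality,
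\begin{equation}\label{Eq:Exchange}
\E H_a\Bigl(W+\frac{S'}n\Bigr)\le\E H_a\Bigl(W+\frac m{n_0}\cdot\frac{S_{n_0}}n\Bigr)\le\E H_a(W)+\frac{mw}{n_0}\le\E H_a(W)+4\theta.
\end{equation}
The same argument gives $\E h_K(S_{n_0+m})\le2nw$.

To pass to the maximum over $a$, regard $\Delta_a:=H_a(W+S'/n)-H_a(W)$ as a locally Lipschitz function of the standard Gaussian matrix $\Xi$ with rows $\xi_1^\top,\ldots,\xi_{n_0+m}^\top$. Let $V:=\sup_{M\in K}\|\Xi M^{1/2}\|_\F$. Since $M^2\preceq M$ on $K$, we have $\|\nabla\Delta_a\|_\F\le4V/n$ almost everywhere. Now $V$ is a $1$-Lipschitz function of $\Xi$, and $\E V^2\le n_0+m+\E h_K(S_{n_0+m})\le2n(1+w)$. Gaussian concentration therefore gives $\|V\|_{L^r}\lesssim\{n(1+w)+r\}^{1/2}$.

The Maurey--Pisier inequality \citep[Theorem~2.2]{Pisier1986} implies that $\|G-\E G\|_{L^r}\lesssim\sqrt r\,\|\nabla G\|_{L^r}$ for a locally Lipschitz function $G$ of a standard Gaussian vector. As $A^{1/r}\le e$, we deduce from this and~\eqref{Eq:Parameters} that
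\[
\E\max_{a\in[A]}|\Delta_a-\E\Delta_a|\lesssim\frac{\sqrt{rn(1+w)+r^2}}{n}\lesssim\theta.
\]
Together with~\eqref{Eq:Exchange}, this shows that
\begin{equation}\label{Eq:Extra}
\E F(S'/n)\lesssim\theta.
\end{equation}

\emph{Step 2: passage to random signs.} For $z\in\mathbb R^{m\times q}$, define
\[
T(z):=\frac2{\pi n}\bigl\{z^\top z-\diag(z^\top z)\bigr\}.
\]
This is a multilinear polynomial of degree two, and $\|T(z)\|_\op\le q$ on $[-1,1]^{m\times q}$. Let $\varepsilon\in\{-1,1\}^{m\times q}$ be the matrix of signs of the $m$ additional observations. Then $\E(S'/n\mid\varepsilon,W)=T(\varepsilon)$, so by Jensen's inequality and~\eqref{Eq:Extra},
\begin{equation}\label{Eq:Signs}
\E F\bigl(T(\varepsilon)\bigr)\lesssim\theta.
\end{equation}
Similarly, $\E h_K(T(\varepsilon))\le\E h_K(S_m/n)\le w$, because $m\le n_0$.

On the cube, $F\circ T$ agrees with $G(z):=F\bigl(\frac2{\pi n}(z^\top z-mI_q)\bigr)$. This function is convex on $\mathbb R^{m\times q}$, being a supremum of convex quadratics, and at each $z$ it has a subgradient $4zM/(\pi n)$ with $M\in K$. If $\varepsilon^{(e)}$ denotes $\varepsilon$ with the entry $e$ negated, then the Efron--Stein inequality and convexity give
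\begin{equation}\label{Eq:Variance}
\Var\{G(\varepsilon)\mid W\}\le\frac12\sum_e\E\bigl[\{G(\varepsilon)-G(\varepsilon^{(e)})\}_+^2\bigm|W\bigr]\le\frac4{n^2}\E h_K(\varepsilon^\top\varepsilon)\lesssim\frac{1+w}n\lesssim\theta^2.
\end{equation}

\emph{Step 3: comparison with a sparse signal.} Condition on $W$. By Lemma~\ref{Lem:Factor}, $F$ is $5R^3$-factorable. Let
\[
D:=\lceil\log_2(600R^7n)\rceil,\qquad\rho^{-2}:=10^4\log(3mq),\qquad\gamma_0:=\frac1{26\sqrt{m(k^2/q+D)}}.
\]
We have $\rho^{-2}\lesssim\ell$ and $k^2/q+D\lesssim k^2/q_*$. Hence
\[
\frac{2\rho^2\gamma_0mk}{\pi n}\ge c_0\,\theta_*\sqrt{\frac mn}\ge c_0\,\theta_*\sqrt{\frac\theta w}=\frac{c_0\theta}{\sqrt\delta}=\tau
\]
for a universal constant $c_0>0$, which we now fix. Choose $\gamma\in(0,\gamma_0]$ such that $2\rho^2\gamma mk/(\pi n)=\tau$. Let $g$ be uniform on $\{-1,1\}^m$, independent of everything else, and set $\mu:=\sqrt{\gamma k}\,gv^\top\in[-1,1]^{m\times q}$. Then
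\[
T(\rho\mu)=\tau\bigl\{vv^\top-\diag(vv^\top)\bigr\}.
\]
By Lemma~\ref{Lem:Kernel}, the hypothesis of Lemma~\ref{Lem:Comparison} holds for $\mu$. The error term in that lemma is at most $24(5R^3)^2q\,2^{-D}\le1/n\le\theta$. Applying the lemma, averaging over $W$, and using~\eqref{Eq:Signs} and~\eqref{Eq:Variance}, we conclude that
\[
\E F(\tau vv^\top)\le\E F\bigl(T(\rho\mu)\bigr)+\frac\tau k\lesssim\theta,
\]
where $\tau/k\lesssim\theta$ by the last inequality in~\eqref{Eq:Parameters}.
\end{proof}

In the remaining lemmas, $R$ denotes an arbitrary positive integer. We call $F:\mathbb S^q\to\mathbb R$ \emph{$R$-factorable} if $F=\sup_xf_x$ for a family of affine functions $f_x$, each $1$-Lipschitz in operator norm, and there exist $Q(Y),B_x\in\mathbb S_+^R$ such that $F(Y)-f_x(Y)=\langle Q(Y),B_x\rangle$ for all $Y$ and $x$. The next lemma is the usual factorisation of slacks \citep{Gouveia2013}.

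\begin{lemma}\label{Lem:Factor}
If $\Omega_1,\ldots,\Omega_A$ are penalties on $\mathcal F_q$ of size at most $R$ and $W\in\mathbb S^q$, then $F(Y):=\max_a\{H_a(W+Y)-H_a(W)\}$ is $A(R+1)$-factorable.
\end{lemma}

\begin{proof}
Let $(\mathcal U_a,\pi_a,\psi_a)$ represent $\Omega_a$. For $U\in\mathcal U_a$, set
\[
f_{a,U}(Y):=\langle W+Y,\pi_a(U)\rangle-\psi_a(U)-H_a(W).
\]
These functions are $1$-Lipschitz and have supremum $F$. The range of an element of $\mathcal U_a$ of maximal rank contains the ranges of all other elements. After restriction to this subspace, the programme defining $H_a(W+Y)$ is strictly feasible and has a finite value. Strong duality then yields $Q_a(Y)\in\mathbb S_+^R$ such that
\[
H_a(W+Y)-H_a(W)-f_{a,U}(Y)=\langle Q_a(Y),U\rangle\qquad\text{for all }U\in\mathcal U_a.
\]
Let $Q(Y)$ be block diagonal, with two blocks for each $a$, namely $Q_a(Y)$ and the non-negative scalar $F(Y)-H_a(W+Y)+H_a(W)$. Let $B_{a,U}$ have $U$ and $1$ in the two blocks belonging to $a$, and zeros elsewhere. This is the required factorisation.
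\end{proof}

We identify a scalar or matrix-valued function $f$ on $\{-1,1\}^N$ with its multilinear extension $f(z)=\sum_{S\subseteq[N]}\hat f(S)z^S$, where $z^S:=\prod_{e\in S}z_e$. For $z\in[-1,1]^N$, the value $f(z)$ is a convex combination of the values on the cube. We write $f^{=j}$ and $f^{\le j}$ for the parts of degree $j$ and of degree at most $j$, and take $L^r$ norms under the uniform distribution on the cube. Finally, let
\[
\rho_N:=\{10^4\log(3N)\}^{-1/2},\qquad\kappa_D(u,u'):=\sum_{1\le|S|\le2D}u^Su'^S.
\]
The kernel $\kappa_D$ is the one that appears in low-degree likelihood ratio calculations \citep{Hopkins2018}.

\begin{lemma}\label{Lem:Comparison}
Let $F$ be $R$-factorable, and let $T:\mathbb R^N\to\mathbb S^q$ be a multilinear polynomial of degree at most $2D$ with $\|T\|_\op\le\Lambda$ on $[-1,1]^N$. Let $\mu$ be a random vector with finite support $\mathcal X\subseteq[-1,1]^N$ such that $\E|\kappa_D(u,\mu)|\le1$ for all $u\in\mathcal X$. If $\varepsilon$ is uniform on $\{-1,1\}^N$, then
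\[
\E F\bigl(T(\rho_N\mu)\bigr)\le\E F\bigl(T(\varepsilon)\bigr)+\bigl\{\Var F\bigl(T(\varepsilon)\bigr)\bigr\}^{1/2}+24R^2\Lambda\,2^{-D}.
\]
\end{lemma}

\begin{proof}
Write $\rho:=\rho_N$. Let $\Phi$ be the matrix with entries $\mathbb P(\mu=u)^{1/2}u^S$, for $u\in\mathcal X$ and $1\le|S|\le2D$. Then $\Phi\Phi^\top$ is similar to the matrix with entries $\kappa_D(u,u')\mathbb P(\mu=u')$, whose absolute row sums are at most one. So $\|\Phi\|_\op\le1$. Applying this entrywise, we have for every scalar or matrix-valued $f$ that
\begin{equation}\label{Eq:Transfer}
\E\|f^{\le2D}(\mu)-\hat f(\emptyset)\|_\F^2\le\sum_{S\ne\emptyset}\|\hat f(S)\|_\F^2,\qquad\text{and hence}\qquad\E\|f^{\le2D}(\mu)\|_\F\le\sqrt2\,\|f\|_{L^2}.
\end{equation}

Fix $\eta>0$. For each $u\in\mathcal X$, choose a member $f_u$ of the defining family of $F$ with $f_u(T(\rho u))\ge F(T(\rho u))-\eta$. Let $G$ be the restriction of $F\circ T$ to the cube. There are $Q(z),B_u\in\mathbb S^R_+$ such that
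\begin{equation}\label{Eq:Slack}
G(z)-f_u(T(z))=\langle Q(z),B_u\rangle\qquad\text{for }z\in\{-1,1\}^N,\ u\in\mathcal X.
\end{equation}
By the Lipschitz property, these quantities are at most $4\Lambda+\eta$.

We next rescale the factors \citep[cf.][]{Briet2015}. If all $B_u$ vanish, take $Q=0$. Otherwise, restrict to the span of their ranges, and choose a probability vector $\nu$ on $\mathcal X$ that maximises the determinant of $\bar B:=\sum_u\nu_uB_u$. Replacing $B_u$ by $\bar B^{-1/2}B_u\bar B^{-1/2}$ and $Q$ by $\bar B^{1/2}Q\bar B^{1/2}$ preserves~\eqref{Eq:Slack} and makes $\bar B$ the identity. Differentiating the log-determinant in the direction $B_u-\bar B$ shows that $\tr B_u\le R$. Averaging~\eqref{Eq:Slack} over $\nu$ shows that $\tr Q(z)\le4\Lambda+\eta$.

By Lemma~\ref{Lem:Approx}, there is a function $\tilde Q$ of degree at most $2D$, positive semidefinite on the cube, such that $\mathcal E(z):=Q(\rho z)-\tilde Q(z)$ satisfies $\|\mathcal E\|_{L^2}\le4R(4\Lambda+\eta)2^{-D}$. The identity~\eqref{Eq:Slack} holds for the multilinear extensions. Substitute $\rho z$ for $z$, retain the terms of degree at most $2D$, and evaluate at $z=u$. Since $f_u\circ T$ is multilinear of degree at most $2D$, and $\tilde Q(u)\succeq0$, we obtain
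\[
G^{\le2D}(\rho u)-f_u(T(\rho u))=\langle\tilde Q(u)+\mathcal E^{\le2D}(u),B_u\rangle\ge-R\|\mathcal E^{\le2D}(u)\|_\F.
\]
Now set $u=\mu$, and apply~\eqref{Eq:Transfer} to $z\mapsto G(\rho z)$ and to $\mathcal E$. This gives
\[
\E F\bigl(T(\rho\mu)\bigr)\le\eta+\E G(\varepsilon)+\{\Var G(\varepsilon)\}^{1/2}+4\sqrt2R^2(4\Lambda+\eta)2^{-D},
\]
and we let $\eta\to0$.
\end{proof}

The proof of the next lemma tensorises a two-point inequality for Schatten norms. This follows the pattern of the matrix hypercontractive inequality of \citet{BenAroya2008}, which rests on \citet{Ball1994}.

\begin{lemma}\label{Lem:Approx}
Let $Q:\{-1,1\}^N\to\mathbb S_+^R$ satisfy $\tr Q\le\Lambda$. For every $D\in\mathbb N$, there exists $\tilde Q:\{-1,1\}^N\to\mathbb S_+^R$ of degree at most $2D$ such that
\[
\|Q(\rho_N\,\cdot)-\tilde Q\|_{L^2}\le4R\Lambda\,2^{-D}.
\]
\end{lemma}

\begin{proof}
Fix $\rho:=\rho_N$, $r:=1+1/\log(3N)\in(1,2)$ and $\omega:=33$, so that $8\omega^r\rho^2\le r-1$. For $z\in\{-1,1\}^j$, let $V_j(z)$ be the $R\times2^jR$ matrix with blocks $\omega^{-|S|/2}z^SI_R$, indexed by $S\subseteq[j]$. We claim that for every $j\ge0$ and every $Q:\{-1,1\}^j\to\mathbb S_+^R$, there exists $\Gamma\in\mathbb S_+^{2^jR}$ such that
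\begin{equation}\label{Eq:Gram}
Q(\rho z)=V_j(z)\Gamma V_j(z)^\top\ \text{ for all }z\in\{-1,1\}^j,\qquad\tr\Gamma^r\le2^{-j}\sum_z\tr Q(z)^r.
\end{equation}

For $j=0$, take $\Gamma=Q$. For the inductive step, let $\Gamma_\pm$ be the matrices for $Q(\cdot,\pm1)$, and set $P:=(\Gamma_++\Gamma_-)/2$ and $\Delta:=(\Gamma_+-\Gamma_-)/2$. With $A_0$ and $A_1$ as in Lemma~\ref{Lem:TwoPoint}, define
\[
\Gamma:=\begin{pmatrix}A_0\\ \sqrt\omega A_1\end{pmatrix}\begin{pmatrix}A_0&\sqrt\omega A_1\end{pmatrix}.
\]
Write $z=(z',z_j)$. Since $(A_0+z_jA_1)^2=P+\rho z_j\Delta$, we have
\[
V_j(z)\Gamma V_j(z)^\top=V_{j-1}(z')(P+\rho z_j\Delta)V_{j-1}(z')^\top=Q(\rho z).
\]
Moreover, $\tr\Gamma^r=\tr(A_0^2+\omega A_1^2)^r\le(\tr\Gamma_+^r+\tr\Gamma_-^r)/2$ by Lemma~\ref{Lem:TwoPoint}. This proves~\eqref{Eq:Gram}.

Now take $j=N$ and let $L(z):=V_N(z)\Gamma^{1/2}$, so that $Q(\rho z)=L(z)L(z)^\top$ on the cube. By~\eqref{Eq:Gram}, $(\tr\Gamma^r)^{1/r}\le\Lambda$. Let $\Pi_i$ be the projection onto the blocks with $|S|=i$, which has rank at most $RN^i$. By H\"older's inequality for Schatten norms, and since $N^{1-1/r}\le e$,
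\[
\|L^{=i}\|_{L^2}^2=\omega^{-i}\tr(\Pi_i\Gamma)\le\omega^{-i}(RN^i)^{1-1/r}\Lambda\le R\Lambda(e/\omega)^i.
\]
Bonami's lemma states that $\|f\|_{L^4}\le3^{i/2}\|f\|_{L^2}$ for a scalar function $f$ of degree $i$ \citep[Chapter~9]{ODonnell2014}. It extends to matrix-valued functions by Minkowski's inequality. As $3e/\omega\le1/4$, we obtain $\|L^{=i}\|_{L^4}\le2^{-i}\sqrt{R\Lambda}$. Thus $\|L-L^{\le D}\|_{L^4}\le2^{-D}\sqrt{R\Lambda}$, while $L$ and $L^{\le D}$ have $L^4$ norm at most $2\sqrt{R\Lambda}$. Define $\tilde Q:=L^{\le D}(L^{\le D})^\top$ on the cube. The result follows from the Cauchy--Schwarz inequality and the identity
\[
LL^\top-\tilde Q=(L-L^{\le D})L^\top+L^{\le D}(L-L^{\le D})^\top.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lem:TwoPoint}
Let $r\in(1,2)$, $\omega\ge1$ and $\rho>0$ satisfy $8\omega^r\rho^2\le r-1$. Let $P$ and $\Delta$ be symmetric with $P\pm\Delta\succeq0$, and define $A_0$ and $A_1$ by $A_0\pm A_1=(P\pm\rho\Delta)^{1/2}$. Then
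\[
\tr(A_0^2+\omega A_1^2)^r\le\frac12\bigl\{\tr(P+\Delta)^r+\tr(P-\Delta)^r\bigr\}.
\]
\end{lemma}

\begin{proof}
By restricting to the range of $P$, we may assume that $P$ is positive definite. Let $P_s:=P+s\Delta$ and $\phi(s):=\tr P_s^r$. Fix $s\in(-1,1)$ and work in an eigenbasis of $P_s$, with eigenvalues $\lambda_i$. The formula for derivatives of matrix functions and the integral representation of $t^{r-1}$ \citep[Chapter~V]{Bhatia1997} give
\begin{equation}\label{Eq:Second}
\phi''(s)=r\sum_{i,j}\Delta_{ij}^2\,\frac{\lambda_i^{r-1}-\lambda_j^{r-1}}{\lambda_i-\lambda_j}=c_r\int_0^\infty u^{r-1}\tr\bigl[\{(P_s+uI)^{-1}\Delta\}^2\bigr]\,du,
\end{equation}
where $c_r>0$ depends only on $r$, and the quotient is read as a derivative when $\lambda_i=\lambda_j$. The map $U\mapsto\tr(U\Delta U\Delta)$ is increasing on the positive semidefinite cone. Hence the last expression in~\eqref{Eq:Second} is decreasing in $P_s$, and it is homogeneous of degree $r-2$ in $P_s$. Since $(1-|s|)P\preceq P_s\preceq2P$, we have
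\begin{equation}\label{Eq:Comparable}
\tfrac12\phi''(0)\le\phi''(s)\le(1-|s|)^{r-2}\phi''(0).
\end{equation}
Integrating the lower bound twice yields
\begin{equation}\label{Eq:Gap}
\tfrac12\{\phi(1)+\phi(-1)\}-\phi(0)\ge\tfrac14\phi''(0).
\end{equation}

Let $B_s$ be the derivative of $s\mapsto P_s^{1/2}$. In the same basis, it has entries $\Delta_{ij}/(\sqrt{\lambda_i}+\sqrt{\lambda_j})$. By~\eqref{Eq:Second} and the mean value theorem,
\[
\tr(P_s^{r-1}B_s^2)\le\sum_{i,j}\Delta_{ij}^2\max(\lambda_i,\lambda_j)^{r-2}\le\frac{\phi''(s)}{r(r-1)}.
\]
The function $t^{r-1}$ is operator monotone, so $P^{r-1}\preceq(1-|s|)^{1-r}P_s^{r-1}$. Combining this with~\eqref{Eq:Comparable}, we find for $|s|\le\rho\le1/2$ that
\[
\|P^{(r-1)/2}B_s\|_\F^2\le\frac{2\phi''(0)}{r(r-1)}.
\]
As $A_1=\frac12\int_{-\rho}^\rho B_s\,ds$, it follows that $\tr(P^{r-1}A_1^2)\le2\rho^2\phi''(0)/\{r(r-1)\}$.

Finally, $A_0^2+A_1^2=P$, so $P':=A_0^2+\omega A_1^2$ satisfies $P'\preceq\omega P$ and $P'-P=(\omega-1)A_1^2$. By convexity of $U\mapsto\tr U^r$ and operator monotonicity,
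\[
\tr P'^r-\phi(0)\le r(\omega-1)\tr(P'^{r-1}A_1^2)\le r\omega^r\tr(P^{r-1}A_1^2)\le\frac{2\omega^r\rho^2}{r-1}\,\phi''(0)\le\tfrac14\phi''(0).
\]
Comparison with~\eqref{Eq:Gap} completes the proof.
\end{proof}

The last lemma is an analogue for signs of the low-degree calculation of \citet{Ding2024}.

\begin{lemma}\label{Lem:Kernel}
Let $\mu:=\sqrt{\gamma k}\,gv^\top$, where $g$ is uniform on $\{-1,1\}^m$ and $v$ is an independent, uniformly distributed flat $k$-sparse vector in $\mathbb R^q$. If $26\gamma\sqrt{m(k^2/q+D)}\le1$, then $\E|\kappa_D(u,\mu)|\le1$ for every $u$ in the support of $\mu$.
\end{lemma}

\begin{proof}
Let $u=\sqrt{\gamma k}\,g'v'^\top$, and let $a$ be the cardinality of the intersection of the supports of $v$ and $v'$. The entrywise product of $u$ and $\mu$ has $ma$ non-zero entries, which we write as $\gamma\chi_1,\ldots,\gamma\chi_{ma}$ with $\chi_i\in\{-1,1\}$. Conditional on $a$, we have $\sum_i\chi_i=G_1G_2$, where $G_1$ and $G_2$ are independent sums of $m$ and of $a$ random signs respectively. Moreover, $\kappa_D(u,\mu)=\sum_{j=1}^{2D}\gamma^js_j$, where $s_j$ is the coefficient of $t^j$ in $\prod_i(1+t\chi_i)$.

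If $a=0$, then all these $s_j$ vanish, so suppose that $a\ge1$. For complex $t$, we have $|1+t\chi_i|^2\le\exp(2\chi_i\,\mathrm{Re}\,t+|t|^2)$, and so
\[
\Bigl|\prod_i(1+t\chi_i)\Bigr|\le\exp\bigl(|t||G_1G_2|+|t|^2ma/2\bigr).
\]
Cauchy's estimate on the circle of radius $j/Y_j$, where $Y_j:=|G_1G_2|+\sqrt{jma}$, gives $|s_j|\le(e^{3/2}Y_j/j)^j$. By Khintchine's inequality, the conditional $L^j$ norms of $G_1$ and $G_2$ are at most $\sqrt{jm}$ and $\sqrt{ja}$. Therefore $\E(|s_j|\mid a)\le(9\sqrt{ma})^j$.

The variable $a$ is hypergeometric with mean $k^2/q$, so $\E e^a\le e^{2k^2/q}$ \citep[Theorem~4]{Hoeffding1963}. Hence $\E(a-2k^2/q)_+^j\le j!$, and $\|a\|_{L^j}\le2k^2/q+j$. We conclude that
\[
\E|\kappa_D(u,\mu)|\le\sum_{j=1}^{2D}\Bigl\{9\gamma\sqrt{2m(k^2/q+D)}\Bigr\}^j\le\sum_{j\ge1}2^{-j}=1.\qedhere
\]
\end{proof}

\end{document}
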